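\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\KH}{KH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\La}{\Lambda}
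\newcommand{\hD}{\hat\Delta}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}

\title{\bf Cohomological Hasse principle for schemes over henselian local rings of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be an excellent henselian local ring whose residue field has cohomological dimension at most $c$. Let $X$ be a regular connected scheme, proper over $R$ and different from its closed fibre $Y$. It is shown that the Kato complex of $X$, with coefficients invertible in $R$, is exact if $c\ge1$. P. Forr\'e proved this for the discrete valuation rings of higher local fields; here neither the dimension of $R$ nor the nature of its residue field is restricted. If $R$ contains a field and $X$ is projective, then $c=0$ is allowed, and all Bloch--Ogus complexes of degree $q>\dim Y+c$ with coefficients of prime order are exact. This bound is optimal. Both results are deduced from a proper base change theorem for motivic cohomology. As applications we obtain local-global principles for function fields and the finiteness of certain motivic cohomology groups.
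\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

By the theorem of Brauer, Hasse and Noether, a Brauer class over a global field is determined by its local invariants. K. Kato (cf. \cite{Kat86}) expressed principles of this kind as the exactness of complexes of Bloch--Ogus type. For an excellent regular scheme $X$ and an integer $n$ invertible on $X$, these are the complexes $C^q(X,\Z/n)$:
\[0\to\bigoplus_{x\in X^{(0)}}H^q(\kappa(x),\Z/n(q-1))\to\bigoplus_{x\in X^{(1)}}H^{q-1}(\kappa(x),\Z/n(q-2))\to\cdots,\]
where $X^{(a)}$ is the set of points of codimension $a$.

In this introduction $R$ is an excellent henselian local ring with residue field $k$, the integer $n$ is invertible in $R$, and $X$ is a regular connected scheme, proper over $R$, with closed fibre $Y\ne X$. If $\cd_\ell k\le c$ for the primes $\ell\mid n$, then $C^q(X,\Z/n)=0$ for $q>\dim X+c$. The complex with $q=\dim X+c$ is the \emph{Kato complex}. Its term in homological degree $a$ is
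\[\bigoplus_{\dim\ol{\{x\}}=a}H^{a+c}(\kappa(x),\Z/n(a+c-1)),\]
and its homology groups are denoted by $\KH_a(X,\Z/n)$. The following is known (cf. \cite{KS12} for $N=1$ and \cite{For16} in general).

\begin{Thm}[M. Kerz, S. Saito, P. Forr\'e]\label{known}
Let $R$ be the complete discrete valuation ring of an $N$-local field, let $c=N$, and let $n$ be prime to the final residue characteristic. Then $\KH_a(X,\Z/n)=0$ for all $a$.
\end{Thm}

The proofs descend to varieties over a finite field and use weights. For general residue fields there are local-global principles for relative curves (cf. \cite{HHK14}). For $\dim R>1$ the results known to us are essentially confined to $\dim X=2$ (cf. \cite{Sai87}, \cite{Hu17}). We remove the restrictions on the dimension and on the residue field together.

\begin{Thm}[Cohomological Hasse principle]\label{A}
Let $R$ be any excellent henselian local ring, and let $\cd_\ell k\le c$ for all $\ell\mid n$. Assume that $c\ge1$, or that $R$ contains a field and $X$ is projective over $R$. Then
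\[\KH_a(X,\Z/n)=0\qquad\text{for all }a\in\Z.\]
\end{Thm}

Neither regularity of $R$ nor flatness of $X$ is assumed. For instance, $X$ may be a resolution of the singularities of $R$.

When $\dim R>1$, the dimension of $Y$ can be much smaller than that of $X$. The natural question is then which of the complexes below the Kato complex are exact. Put
\[\delta:=\begin{cases}\dim Y,&\text{if $R$ contains a field and $X$ is projective over $R$,}\\ \dim X,&\text{otherwise.}\end{cases}\]

\begin{Thm}[Exactness in lower degrees]\label{B}
Let $\ell$ be a prime invertible in $R$ with $\cd_\ell k\le c$. Then $C^q(X,\Z/\ell)$ is exact for all $q>\max(\delta,\dim Y+c)$.
\end{Thm}

For projective $X$ in equal characteristic the range is $q>\dim Y+c$, and this is optimal (see \ref{sharp}). Both theorems come from the following statement, in which $k$ is arbitrary.

\begin{Thm}[Proper base change]\label{C}
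The restriction map of motivic cohomology groups
\[H^i(X,\Z/n(j))\longrightarrow H^i(Y,\Z/n(j))\]
is an isomorphism for all $i$ and all $j\ge\delta$.
\end{Thm}

For discrete valuation rings and $j=\dim Y$, such an isomorphism was conjectured by M. Kerz, H. Esnault and O. Wittenberg (\cite{KEW16} Conj. 10.3). Results in the highest degrees are due to them, to S. Saito and K. Sato \cite{SS10}, and to M. L\"uders \cite{Lud16}.

The proof uses no weights. Let $\alpha$ be a cohomology class of the pair $(X,Y)$. A rigidity theorem shows that, for large $m$, the product $\alpha\cdot\{t_1,\dots,t_m\}$ vanishes over the henselization of $\A^m_R$ at the generic point of the closed fibre. The symbols $\{t_i\}$ are then cancelled one at a time. The obstruction to cancellation is a complex built from semi-local simplices, and a moving lemma shows that this complex is acyclic.

Several steps adapt known ideas. The rigidity argument is that of A. Suslin and O. Gabber in the form of \cite{SV96}; for affine pairs over a field see \cite{Dru18}. Henselized and semi-local simplices occur in the work of M. Levine (cf. \cite{Lev07}, \cite{Lev08}). Lemma \ref{kron} is a variant of Suslin's equidimensionality theorem \cite{Sus00}. Moving cycles by blowing up faces goes back to S. Bloch \cite{Blo94}. The cancellation is modelled on V. Voevodsky's \cite{Voe10}, which J. Ayoub carried over to rigid geometry \cite{Ayo15}. The auxiliary purity statement \ref{purity} follows Gabber's strategy for \'etale cohomology (cf. \cite{ILO14} XVI).

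In mixed characteristic our method does not reach the degrees $\dim Y+c<q\le\dim X$. In particular it does not treat the Kato complex for $c=0$ there. Torsion at the characteristic of $k$ is not considered.

\section{Geometry over henselian local rings}

\begin{Not}
We fix a prime $\ell$ and put $\La=\Z/\ell$. Schemes are separated, noetherian and of finite dimension, and $\ell$ is invertible on them. Presheaves on affine schemes of finite type are extended to limits of such schemes by taking colimits. Complexes are regarded as objects of the derived $\infty$-category. The realization of a simplicial complex $P_\bullet$, i.e. its direct sum total complex, is denoted by $|P_\bullet|$.

Let $S$ be local, with closed point $s$ and residue field $k$. For an affine $S$-scheme $T$ we write $T_s$ for the closed fibre and $T^h$ for the henselization along $T_s$. We use two standard facts about an affine henselian pair $(T,T_0)$.
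\begin{enumerate}
\item[\bf H1:] Smooth affine schemes and their sections, and line bundles and their isomorphisms, lift from $T_0$ to $T$ (cf. \cite{Elk73}).
\item[\bf H2:] If $W\to T$ is of finite type and $W_{T_0}\to T_0$ is finite, then $W$ is the disjoint union of a finite $T$-scheme and a scheme with empty fibre over $T_0$. This follows from Zariski's main theorem by lifting an idempotent.
\end{enumerate}
\end{Not}

The following is a relative version of a notion from \cite{Voe00}.

\begin{Def}
A \emph{pretheory} on $S$ is a presheaf $h$ of $\La$-modules on affine $S$-schemes of finite type, taking disjoint unions to products, together with transfers $h(D)\to h(T)$ for all finite flat lci maps $D\to T$. The following is required.
\begin{enumerate}
\item Transfers commute with base change, and the transfer of the identity is the identity.
\item Let $C\to T$ be a smooth affine curve. For an effective Cartier divisor $D\subseteq C$, finite and flat over $T$, let $\phi_D$ be the composite $h(C)\to h(D)\to h(T)$. Then $\phi_{D+D'}=\phi_D+\phi_{D'}$.
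\end{enumerate}
It is \emph{homotopy invariant} if $h(T)=h(T\times\A^1)$ for all $T$.
\end{Def}

\begin{Lem}[Rigidity]\label{rigid}
Let $h$ be a homotopy invariant pretheory on $S$, and let $(T,T_0)$ be an affine henselian pair over $S$.
\begin{enumerate}
\item Let $C\to\A^1_T$ be affine, \'etale, and an isomorphism over $T_0$. Let $c_0,c_1$ be the sections of $C\to T$ lifting $0$ and $1$. Then $c_0^*=c_1^*:h(C)\to h(T)$.
\item Two sections of a smooth affine map $W\to T$ which agree on $T_0$ induce the same map $h(W)\to h(T)$.
\end{enumerate}
\end{Lem}
\begin{proof}
1.) We may shrink $C$ to any affine open neighbourhood of $\A^1_{T_0}$, since such a neighbourhood contains both sections. By Zariski's main theorem $C$ is open in a scheme $\ol C$ which is finite over $\PP^1_T$. We first arrange that the Cartier divisor $D=c_0(T)$ is ample.

As $D$ is affine, the maps $H^1(\ol C,\OO((m-1)D))\to H^1(\ol C,\OO(mD))$ are surjective. These modules are noetherian, so the maps are bijective for large $m$. Then all sections of $\OO(mD)|_D$ extend, and $\OO(mD)$ is globally generated. The Stein factorization of the resulting map to projective space contracts only those components of fibres which miss $D$. So it is an isomorphism near $\A^1_{T_0}$. We shrink $C$ and replace $\ol C$ by this contraction.

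Put $C_\infty=\ol C\sm C$. Let $M\in\Pic(\ol C,C_\infty)$ be a line bundle with a trivialization on $C_\infty$. For large $m$ the trivialization extends to a section of $M(mD)$. Its zero scheme $D'$ is closed in $\ol C$ and contained in the affine scheme $C$. Hence $D'$ is a Cartier divisor, finite and flat over $T$. Any two such sections are joined by a linear family of such sections. Therefore $M\mapsto\phi_{D'}-m\phi_D$ is a well-defined homomorphism
\[\Pic(\ol C,C_\infty)/\ell\longrightarrow\Hom(h(C),h(T)),\]
and it sends $\OO(c_i)$ to $c_i^*$.

Let $q:C\to T$ be the projection. By Kummer theory $\Pic(\ol C,C_\infty)/\ell$ embeds into $H^2_\et(T,Rq_!\mu_\ell)$. By proper base change and its affine analogue \cite{Gab94}, this group equals $H^2_\et(T_0,Rq_!\mu_\ell)=H^0(T_0,\La)$. There both sections have the class $1$.

2.) Call the sections $w_0,w_1$. After multiplying $W$ with a vector bundle on $T$, the normal bundle of $w_0$ is trivial. After shrinking $W$ there is then an \'etale map $e:W\to\A^r_T$ with $ew_0=0$. The point $a=ew_1$ vanishes on $T_0$. Pull $W$ back along $\A^1_T\to\A^r_T$, $\lambda\mapsto\lambda a$. Over $T_0$ the pullback contains $\A^1_{T_0}$ as an open and closed part. A suitable affine open neighbourhood of this part is a curve as in 1.), and $c_i$ maps to $w_i$.
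\end{proof}

Let $S$ be henselian local. Give the category of smooth affine $S$-schemes the topology whose coverings are the \'etale families which are Nisnevich coverings on the closed fibre. Write $P\mapsto P^\dagger$ for the sheafification of presheaves of complexes. Thus $P^\dagger(T)$ is the Nisnevich hypercohomology of $T_s$ with coefficients in the inverse image of $P|_T$. In particular $P^\dagger(S)=P(S)$, and $P^\dagger(T)=0$ if $T_s=\emptyset$.

\begin{Prp}\label{fibre}
Let $S$ be henselian local.
\begin{enumerate}
\item For a homotopy invariant pretheory $h$ there is a homotopy invariant presheaf $h_s$ on smooth affine $k$-schemes with $h(T^h)=h_s(T_s)$, naturally in the smooth affine $S$-scheme $T$.
\item Let $k$ be perfect. If the cohomology presheaves of $P$ are restrictions of homotopy invariant pretheories, then $P^\dagger$ is $\A^1$-invariant.
\end{enumerate}
\end{Prp}
\begin{proof}
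1.) By {\bf H1} smooth affine $k$-schemes lift, and their morphisms lift to the henselizations. By \ref{rigid}.2 the induced maps on $h$ do not depend on the lifts. By \ref{rigid}.1 the sections $0$ and $1$ of $T_s\times\A^1$ induce the same map on $h_s$ for every $T_s$. This is equivalent to homotopy invariance.

2.) Voevodsky proved the following (\cite{Voe00} Def. 3.1, Thm. 5.6). Let an additive homotopy invariant presheaf on the smooth schemes over a perfect field carry maps $\phi_D$ for relative zero-cycles $D$ on smooth curves. Assume that $\phi_D$ is additive in $D$, commutes with base change, and is the pullback if $D$ is a section. Then the Nisnevich cohomology groups of the associated sheaf are homotopy invariant. Since the Nisnevich cohomological dimension is finite, the hypercohomology spectral sequence reduces us to giving $h_s$ such a structure.

Let $C_s\to T_s$ be a smooth affine curve, and let $D_s\subseteq C_s$ be an effective divisor which is finite over $T_s$. Lift the curve to $C\to T^h$, and lift $\OO(D_s)$ with its canonical section to $C^h$. By {\bf H2} the zero scheme $D\subseteq C^h$ is finite over $T^h$, and it is flat and lci. Restriction and transfer give
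\[\phi_{D_s}:h(C^h)\to h(D)\to h(T^h).\]
Two lifts of the curve have isomorphic henselizations. Two lifts of the section are joined by a linear family over $(T\times\A^1)^h$. So by 1.) the map $\phi_{D_s}$ does not depend on the choices. The three required properties follow by choosing compatible lifts. In the same way, $\phi_{D_s}$ is compatible with passing to an affine \'etale neighbourhood of $D_s$.

For an arbitrary smooth $k$-scheme $U$, let $h_s(U)$ be the limit of the $h_s(T_s)$ over all smooth affine $T_s\to U$. This presheaf is again homotopy invariant. The maps $\phi$ extend to it, because an affine closed subscheme $D_s$ of a smooth scheme $C_s$ has an affine \'etale neighbourhood. To see this, let $J\to C_s$ be an affine scheme which is a torsor under a vector bundle $E$ (Jouanolou's device). A trivialization over $D_s$ is a section of $E$ on $J|_{D_s}$. Extend it to $J$. Its zero scheme is affine, restricts to $D_s$ over $D_s$, and is \'etale over $C_s$ near $D_s$.
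\end{proof}

\begin{Rem}\label{perfect}
Let $k$ have characteristic $p>0$. Successively adjoining $p$-th roots of units whose residues are not $p$-th powers, we get a henselian local scheme $S'\to S$ with perfect residue field. It is noetherian by EGA $0_{\rm III}$ 10.3.1. For a homotopy invariant pretheory the maps $h(T)\to h(T\times_SS')$ are injective. Indeed, the divisor $D=V(z^p-a)$ of $\A^1_T$ is homotopic to $p\cdot V(z)$. So $h(T)\to h(D)\to h(T)$ is multiplication by $p$.
\end{Rem}

\begin{Cor}\label{acyclic}
Let $S$ be henselian local, and let $h$ be a pretheory which vanishes on all henselian local $S$-schemes. Then the complex $h(\Delta^\bullet_S)$ is acyclic.
\end{Cor}
\begin{proof}
The homology presheaves of $P=h(-\times\Delta^\bullet)$ are homotopy invariant pretheories. By \ref{perfect} we can assume that $k$ is perfect, so that $P^\dagger$ is $\A^1$-invariant. As $h\to P$ is the $\A^1$-localization of presheaves, the map $P\to P^\dagger$ is determined by its restriction to $h$. This restriction factors through $h^\dagger=0$. So $P\to P^\dagger$ is zero. But it is an isomorphism on $S$.
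\end{proof}

We turn to the moving lemma. The coordinates of $\Delta^d$ are $t_0,\dots,t_d$, with $\sum t_i=1$.

\begin{Def}
Let $A$ be a local ring. Let $\hD^d_A$ be the semi-localization of $\Delta^d_A$ at the vertices of the closed fibre. For a presheaf of complexes $P$ on smooth affine $A$-schemes put
\[\sigma_A(P):=|P(\hD^\bullet_A)|.\]
For any ring $B$, let $B(u)$ be the localization of $B[u]$ at the \emph{primitive} polynomials, i.e. those whose coefficients generate the unit ideal. If $T=\Spec B$, we write $T(u)=\Spec B(u)$.
\end{Def}

In a simplicial abelian group every homology class is represented by an element all of whose faces vanish. We call such an element a \emph{normalized cycle}. If a section over $\Delta^d\times\Delta^1$ vanishes on the faces of $\Delta^d$, then its two ends are homologous, by the usual triangulation of the prism. The same holds for the localized simplices.

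\begin{Lem}\label{kron}
The map $|P(\Delta^\bullet_A(u))|\to\sigma_{A(u)}(P)$ is a quasi-isomorphism.
\end{Lem}
\begin{proof}
By the spectral sequence of the simplicial filtration we can assume that $P$ is a presheaf of abelian groups. Call $w\in\OO(\Delta^d_A)[u]$ \emph{admissible} if its value at each vertex is primitive. Then $\hD^d_{A(u)}$ arises from $\Delta^d_A\times\A^1$ by inverting the admissible polynomials.

For $N>0$ put $e_i=1-\lambda+\lambda u^{(i+1)N}$. Consider the rational self-maps $\Phi_\lambda$ of $\Delta^d_A\times\A^1$ given by
\[t_i\longmapsto t_ie_i\Big/\sum\nolimits_jt_je_j,\qquad u\longmapsto u.\]
They preserve the faces and fix the vertices, and $\Phi_0$ is the identity.

Let $w$ be admissible, written as a form of degree $b\ge1$ in $t$, and let $N>\deg_uw$. Consider a point $(t,\lambda)$ of $\Delta^d_A\times\A^1$ with $\lambda\ne0$, and let $i$ be the largest index with $t_i\ne0$. The coefficient of $t_i^b$ in $w$ is primitive. So this monomial contributes to $w(t_0e_0,\dots,t_de_d,u)$ a polynomial of degree at least $b(i+1)N$ in $u$. All other monomials contribute smaller degrees. Hence the polynomial is not zero. The same applies to the denominator $\sum t_je_j$. We conclude:
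\begin{enumerate}
\item[(a)] $\Phi_1$ maps $\Delta^d_A(u)$ into $\{w\ne0\}$.
\item[(b)] If $w$ is primitive, then $\Phi_\lambda$ maps $(\Delta^d_A\times\A^1)(u)$ into $\{w\ne0\}$.
\end{enumerate}

Let $y$ be a normalized cycle on $\hD^d_{A(u)}$. It is defined, with vanishing faces, on some $\{w\ne0\}$. By (a), $\Phi_1^*y$ is a normalized cycle on $\Delta^d_A(u)$ for large $N$. It is homologous to $y$ in $\sigma_{A(u)}(P)$, since $\Phi_\lambda$ fixes the vertices. This proves surjectivity on homology.

Let now $y$ be a normalized cycle on $\Delta^d_A(u)$ which bounds in $\sigma_{A(u)}(P)$. Then $y$ is the last face of a section $y'$ on $\hD^{d+1}_{A(u)}$ whose other faces vanish. For large $N$, (a) shows that $\Phi_1^*y$ is, up to sign, the boundary of the section $\Phi_1^*y'$ on $\Delta^{d+1}_A(u)$. By (b), $\Phi_1^*y$ is homologous to $y$.
\end{proof}

For a smooth projective toric scheme $K$ over $A$, let $\hat K$ be its semi-localization at the torus fixed points of the closed fibre. Thus $\hat\PP^d_A=\hD^d_A$, and the faces are the orbit closures.

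\begin{Lem}\label{toric}
Let $\pi:K\to\PP^d_A$ be given by a smooth projective subdivision of the fan. Let $P$ be a presheaf of abelian groups and $y\in P(\hD^d_A)$ a normalized cycle. Suppose there is $y_\lambda\in P(\hat K\times\A^1)$ which vanishes on each toric divisor and satisfies $y_0=0$ and $y_1=\pi^*y$. Then $y$ bounds in $\sigma_A(P)$.
\end{Lem}
\begin{proof}
Let $\Sing(K)$ be the simplicial set $\Hom_A(\hD^\bullet_A,\hat K)$. We claim that it is contractible. Write $K$ as the quotient of an open subset $U\subseteq\A^M$ by the free action of a split torus. The torsor $U\to K$ has a section $\gamma$ over the semi-local scheme $\hat K$. Let $\gamma_0\in U(A)$ be its value at one fixed point. Then $(1-\lambda)\gamma+\lambda\gamma_0$ defines a map to $\hat K$ from the semi-localization of $K\times\A^1$ at the closed fixed points times $\{0,1\}$. This map induces a simplicial contraction.

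Let $\partial\Sing(K)$ be the union of the $\Sing(K')$ over the orbit closures $K'\ne K$. These are contractible, and their non-empty intersections are of the same form. So $\partial\Sing(K)$ is equivalent to the nerve of the poset of non-zero cones, compatibly with subdivision. This nerve is a sphere, and subdivision induces a homotopy equivalence of the spheres. Hence $\pi$ induces an isomorphism on the homology of the pairs $(\Sing,\partial\Sing)$.

In particular, the identity simplex of $\hD^d_A$ is homologous to the image of a relative cycle $\sum m_is_i$ on $K$. Pulling back $y$ is a chain map on relative chains. So $y$ is homologous to $\sum m_is_i^*\pi^*y$, and the homotopy $y_\lambda$ shows that this sum bounds.
\end{proof}

Let $U$ be a smooth scheme over a field, or a localization of one. Denote by $z_r(U)$ the free $\La$-module on the integral closed subschemes of $U\times\A^r$ which are quasi-finite over $U$ and dominate a component of $U$. This is the presheaf $z_{equi}(\A^r,0)\otimes\La$ (cf. \cite{MVW06} Lect. 16).

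\begin{Thm}[Moving lemma]\label{moving}
Let $A$ be a local ring with infinite residue field $k$. Let $X$ be proper over $A$, with closed fibre $Y$.
\begin{enumerate}
\item If $X$ is essentially smooth over a perfect field and $r>\dim Y$, then the complex $z_r(X\times_A\hD^\bullet_A)$ is acyclic.
\item If $x\in X$ and $r>\dim\ol{\{x\}}$, then the complex $z_r(\hD^\bullet_A\otimes_A\kappa(x))$ is acyclic.
\end{enumerate}
\end{Thm}
\begin{proof}
Suppose that the support $|y|$ of $y\in z_r(U)$ misses a section $a$ of $U\times\A^r$. Pull $y$ back along $v\mapsto a+\lambda(v-a)$. This is an automorphism for $\lambda\ne0$, and the preimage of $|y|$ is closed and misses $\lambda=0$. So we get
\[y_\lambda\in z_r(U\times\A^1),\qquad y_0=0,\quad y_1=y,\tag{1}\]
compatibly with pullback in $U$.

1.) Let $y$ be a normalized cycle. Over $Y\times\{\text{vertices}\}$ its support has dimension at most $\dim Y<r$. So there it misses some point of $\A^r(k)$. Lift this point to $a\in\A^r(A)$. The intersection of $|y|$ with the section $a$ has closed image in $\hD^d_A$, because $X$ is proper. This image contains no closed point, so it is empty. Now (1) shows that $y$ bounds.

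2.) Put $L=\kappa(x)$; this field is infinite. Let $y$ be a normalized cycle of degree $d$. It is defined over $O_L$ for an open neighbourhood $O\subseteq\PP^d_A$ of the vertices. For a general $a\in\A^r(L)$, the set
\[Z=\{t\in O_L:(t,a)\in|y|\}\]
has codimension at least $r$ in each torus orbit.

Let $Z'$ be a component of $Z$ which meets the open torus. Its closure $\ol{Z'}$ in $\ol{\{x\}}\times\PP^d$ satisfies
\[\dim\ol{Z'}\le\dim\ol{\{x\}}+d-r<d.\]
By Abhyankar's inequality, every valuation of the function field of $Z'$ with a centre on $\ol{Z'}$ has rational rank less than $d$. So some non-trivial character of the torus is a unit for this valuation. That is an open condition, and the space of these valuations is quasi-compact. Hence a finite set $\Xi$ of non-trivial characters suffices for all these valuations and all $Z'$.

Choose a smooth projective subdivision $\pi:K\to\PP^d_A$ such that no $\chi\in\Xi$ changes sign on a cone. At each fixed point of $K$, either $\chi$ or $\chi^{-1}$ is then regular and vanishes. Consequently the closure of $Z\cap\Gm^d$ in $X\times_AK$ contains no point over a fixed point: a valuation centred at such a point would have no unit in $\Xi$.

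Next consider $Z_K=\{t:(t,a)\in|\pi^*y|\}$. The support of $\pi^*y$ has pure dimension $d$, so all components of $Z_K$ have dimension at least $d-r$. On the other hand $Z_K\subseteq\pi^{-1}(Z)$, and each orbit of $K$ is flat over an orbit of $\PP^d$. So $Z_K$ meets the toric boundary in dimension less than $d-r$. Thus $Z_K$ lies in the closure of $Z\cap\Gm^d$.

Since $X$ is proper, the image of this closure in $K$ is closed. It misses the fixed points and therefore misses $\hat K$. So (1) applies to $\pi^*y$ over $\hat K\otimes_AL$, and $y$ bounds by \ref{toric}.
\end{proof}

Finally we need an approximation statement. Let $A$ be a regular local ring which contains a field or is a power series ring over a Cohen ring. By Popescu's theorem \cite{Pop86}, $A$ is a filtered colimit, with local transition maps, of local rings $A_\beta$ which are essentially smooth over a prime field or over $\Z_{(p)}$, respectively.

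\begin{Lem}\label{approx}
A regular closed subscheme $X\subseteq\PP^N_A$ descends, for large $\beta$, to a regular closed subscheme $X_\beta\subseteq\PP^N_{A_\beta}$ of the same codimension.
\end{Lem}
\begin{proof}
Cover $X$ by finitely many open sets on which it is defined by equations that are linearly independent in $\mathfrak m_x/\mathfrak m_x^2$ at each point $x$ of $X$. For large $\beta$ the same equations define $X_\beta$. They are then independent at the image of $x$ as well. So $X_\beta$ is regular along the image of $X$. This image contains the closed fibre, and hence all closed points of $X_\beta$.
\end{proof}

\section{Cohomological Hasse principle}

Let $\DM(X)$ be the category of modules over M. Spitzweck's motivic cohomology spectrum with coefficients in $\La$ (cf. \cite{Spi18}). Its unit is denoted by $\La$. For $F\in\DM(S)$ and $T\to S$, let $F(T)$ be the mapping complex from $\La$ to the pullback of $F$, and let $H^a(T,F)$ be its cohomology. The groups $H^i(X,\Z/n(j))$ are defined by the corresponding spectrum with coefficients in $\Z/n$.

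\begin{Rem}\label{facts}
We use the following known properties.
\begin{enumerate}
\item[\bf SIX:] The six operations exist, with localization, smooth and proper base change, and the projective bundle formula. Direct images commute with sums. The presheaf $F(-)$ is $\A^1$-invariant, satisfies Nisnevich descent, and turns limits with affine transition maps into colimits. An object vanishes if its restrictions to all points vanish (cf. \cite{CD19}, \cite{Spi18}). A unit $g$ has a class $\{g\}\in H^1(T,\La(1))$.

\item[\bf GYS:] A quasi-projective lci map $g$ of virtual dimension $e$ has a Gysin transformation $g^*(e)[2e]\to g^!$. It is compatible with composition and Tor-independent base change, and it is invertible for smooth $g$. For proper $g$ it gives a trace $g_*g^*F(e)[2e]\to F$, which satisfies the projection formula. The class of a Cartier divisor is its first Chern class with supports, which is additive (cf. \cite{DJK21}).

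\item[\bf ET:] There is a multiplicative cycle map to \'etale cohomology, compatible with supports and first Chern classes (cf. \cite{Spi18}). For a field $L$ it identifies $H^a(L,\La(j))$ with $H^a(L,\mu_\ell^{\otimes j})$ if $a\le j$. For $a>j$ the first group vanishes (cf. \cite{Voe11}).

\item[\bf CYC:] For $U$ smooth and quasi-projective over a perfect field and $r\ge0$ we have $\La(r)[2r](U)\simeq z_r(U\times\Delta^\bullet)$, naturally in $U$. See \cite{MVW06} Thm. 16.8 and \cite{FV00} Thm. 8.1; for our coefficients resolution of singularities is not needed, by \cite{Kel17}.

\item[\bf DVR:] Let $i$ be the inclusion of the closed point of a discrete valuation ring of mixed characteristic. Then the Gysin map $\La(-1)[-2]\to i^!\La$ is invertible. See \cite{Spi18} \S3 and \S7: on smooth schemes both sides are the same truncation of their \'etale counterparts.
\end{enumerate}
We note two consequences. First, $T\mapsto H^a(T,F)$ is a homotopy invariant pretheory. Indeed, for any smooth curve, $\phi_D$ is multiplication by the class of $D$ followed by the trace with compact supports.

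Second, let $g:X'\to X$ be a projective alteration of regular connected schemes, of degree prime to $\ell$. Then
\[F\to g_*g^*F\to g_*g^!F\to F\quad\text{is invertible.}\tag{2}\]
This composite is multiplication by an element of $H^0(X,\La)$. The \'etale class of that element is constant and equals $\deg g$ at the generic point. So the element is invertible at every point.
\end{Rem}

We do not know a published reference for the next statement in mixed characteristic, so we include a proof.

\begin{Prp}[Purity]\label{purity}
Let $i:Z\to X$ be a closed immersion of codimension $a$ between excellent regular schemes. Then the Gysin map $\La(-a)[-2a]\to i^!\La$ is invertible.
\end{Prp}
\begin{proof}
The claim can be checked at a point $z\in Z$. The completion of $\OO_{X,z}$ is ind-smooth over $\OO_{X,z}$ by \cite{Pop86} and has the same residue field. So we can assume that $X$ is complete local. By Cohen's theorem, \ref{approx} and continuity, we can then assume that $X$ and $Z$ are of finite type over a prime field or over $B=\Spec\Z_{(p)}$. In the first case both are smooth, and {\bf GYS} applies.

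For a regular quasi-projective $f:X\to B$ of virtual dimension $e$, put $\omega_X=f^!\La(-e)[-2e]$. Let $\DD_X$ be the cone of the Gysin map $\La\to\omega_X$. It suffices to show that $\DD_X$ always vanishes. The formation of $\DD_X$ commutes with smooth pullback. It vanishes for smooth schemes over $\Q$ and, by {\bf DVR}, for smooth schemes over $\F_p$. So let $X$ be flat over $B$.

If $g:X'\to X$ is as in (2), then $\La\to\omega_X$ is a retract of $g_*\La\to g_*\omega_{X'}$. So we can replace $X$ by $X'$. By Gabber's theorem (\cite{ILO14} X Thm. 2.4) we can thus assume the following, locally on $X$. The scheme $X$ lies over a discrete valuation ring $V$, quasi-finite over $B$, with prime element $\varpi$. Its reduced closed fibre has strict normal crossings. \'Etale locally $X$ is given by one equation $u^bx^a=\varpi$ in a product of a torus and an affine space, where $u$ are the torus coordinates and some entry of $(a,b)$ is prime to $p$.

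Zariski locally write $\varpi=wx_1^{a_1}\cdots x_r^{a_r}$ with a unit $w$, and put
\[P_a=\Spec V[v^{\pm1},x_1,\dots,x_r]/(vx^a-\varpi).\]
The map $X\times\Gm^r\to P_a$ with coordinates $(w\lambda^{-a},\lambda_ix_i)$ is smooth, as one sees in the \'etale charts. So it suffices to treat $P_a$ for $a\ne0$. We use induction on $\sum a_i$.

Suppose that only one $a_i$ is non-zero. We can then take $r=1$. The object $\DD_{P_a}$ is supported on the smooth curve $x_1=0$. It vanishes at the generic point of this curve by {\bf DVR}. The group $\Gm$ acts on $P_a$ by $(v,x_1)\mapsto(\lambda^{-a}v,\lambda x_1)$, and the two pullbacks of $\DD_{P_a}$ to $\Gm\times P_a$ agree. So the restriction of $\DD_{P_a}$ to a closed point $y$ of the curve vanishes over $\kappa(y)(\lambda)$. Every dense open subset of $\A^1_{\kappa(y)}$ has a closed point of degree prime to $\ell$. Hence the restriction itself vanishes.

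Otherwise we can assume $a_1\ge a_2>0$. Put $a'=(a_1-a_2,a_2,\dots,a_r)$. Let $g:\tilde P\to P_{a'}$ be the blow-up of $\iota:W=V(x_1,x_2)\to P_{a'}$, with exceptional divisor $q:E\to W$. One chart of $\tilde P$ is $P_a$. The overlap of the two charts is isomorphic to an open subset of $P_{(a_1,0,a_3,\dots)}$. By induction $\DD_{\tilde P}$ is therefore supported on two disjoint sections of $q$. So it is enough to show $g_*\DD_{\tilde P}=0$. Since $\DD_E=0$, this means that the Gysin map
\[\gamma:q_*\La(-1)[-2]\longrightarrow\iota^!g_*\La\]
is invertible.

The source of $\gamma$ is $M=\La(-1)[-2]\oplus\La(-2)[-4]$. The cone of $\La\to g_*\La$ is $\iota_*\La(-1)[-2]$, and $\iota^!\La=\La(-2)[-4]$ by induction. The scheme $W$ is smooth over a finite field, so it has no cohomology in negative weights. It follows that the target of $\gamma$ is isomorphic to $M$, and that the endomorphisms of $M$ are triangular with diagonal entries in $\La$. We map the target back to $M$ by two maps: restriction to $E$ followed by the trace of $q$, and the trace of $g$. The composite with $\gamma$ has the diagonal entries $-1$, which is the degree of $\OO(E)$ on the fibres of $q$, and $1$. So $\gamma$ is invertible.
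\end{proof}

\begin{Lem}\label{devissage}
Let $f:Y\to\Spec k$ be proper, where $k$ is a field. Then $f_*\La$ lies in the thick subcategory generated by the $g_*\La$, where $g:W\to\Spec k$ is regular and projective with $\dim W\le\dim Y$.
\end{Lem}
\begin{proof}
By localization and induction on the dimension we can assume that $Y$ is integral. We can also replace $f_*\La$ by $(f|_U)_!\La$ for any dense open $U$. By \cite{ILO14} X Thm. 2.1 there is an alteration $W\to Y$ of degree prime to $\ell$ with $W$ regular and projective. Take $U$ regular, with preimage $U'\subseteq W$. By (2), $(f|_U)_!\La$ is a retract of $(g|_{U'})_!\La$. The latter differs from $g_*\La$ by a term of smaller dimension.
\end{proof}

\begin{Prp}\label{sigma}
Let $A$ be an excellent local ring whose residue field is not algebraic over a finite field. Let $f:X\to\Spec A$ be proper, with closed fibre $Y$. Then $\sigma_A(f_*\La(j))=0$ in each of the following cases.
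\begin{enumerate}
\item $X$ is regular and $j>\dim X$.
\item $X=Y$ and $j>\dim Y$.
\item $A$ is regular and contains a field, $X$ is regular and projective, and $j>\dim Y$.
\end{enumerate}
\end{Prp}
\begin{proof}
The functor $\sigma_A$ is exact and commutes with sums. Contracting $\Delta^d$ shows that $\sigma_A(P)\simeq\sigma_A(P(-\times\Delta^\bullet))$ for every presheaf $P$. So {\bf CYC} allows us to replace $\La(r)[2r]$ by $z_r$ whenever it applies.

1.) By \ref{purity} the coniveau filtration of $\La(j)$ has the graded pieces
\[\bigoplus_{x\in X^{(a)}}x_*\La(j-a)[-2a].\]
Here $j-a>\dim\ol{\{x\}}$, so \ref{moving}.2 applies to each summand.

2.) This follows from 1.) and \ref{devissage}.

3.) By \ref{approx} and continuity we can assume that $A$ is essentially smooth over a prime field. Its residue field can still be taken infinite. Now apply \ref{moving}.1.
\end{proof}

For a henselian local scheme $S=\Spec R$, let $S_m=\Spec R_m$ be the henselization of $\Spec R[t_1,\dots,t_m]$ at the generic point of the closed fibre. Thus $S_m=(S_{m-1})_1$.

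\begin{Prp}\label{symbols}
Let $S$ be henselian local, and let $F\in\DM(S)$ restrict to zero at the closed point. Let $\alpha\in H^a(S,F)$. Then $\alpha\cdot\{t_1,\dots,t_m\}=0$ in $H^{a+m}(S_m,F(m))$ for some $m$.
\end{Prp}
\begin{proof}
By \ref{perfect} we can assume that $k$ is perfect. Let $\Omega P(T)$ be the fibre of $P(T\times\Gm)\to P(T\times\{1\})$. The motivic spectrum underlying $F$ consists of the presheaves $P_m=F(m)[m](-)$ with the equivalences $P_m\simeq\Omega P_{m+1}$ given by multiplication by $\{t\}$.

The functor $\Omega$ preserves $\dagger$-sheaves. So we get maps $P_m^\dagger\to\Omega P^\dagger_{m+1}$. Put
\[P'_m=\colim_r\Omega^rP^\dagger_{m+r}.\]
By \ref{fibre}.2 these are $\A^1$-invariant Nisnevich sheaves, and $P'_m\simeq\Omega P'_{m+1}$. They form a motivic spectrum $F'$ which vanishes on $S\sm\{s\}$.

By localization $F$ is an extension by zero from $S\sm\{s\}$. So the map $F\to F'$ is zero. Hence $\alpha$ vanishes in $\Omega^mP_m^\dagger(S)$ for some $m$. This says that $\alpha\cdot\{t_1,\dots,t_m\}$ vanishes in $P_m^\dagger(\Gm^m\times S)$. It remains to take the stalk at the generic point of the closed fibre, which is $P_m(S_m)$.
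\end{proof}

\begin{Thm}[Cancellation]\label{cancel}
Let $S$ be henselian local and $F\in\DM(S)$. Assume that $\sigma_{R_1(u)}(F(1))=0$. Then the map
\[H^a(S,F)\longrightarrow H^{a+1}(S_1,F(1)),\qquad\alpha\longmapsto\alpha\cdot\{t\},\]
is injective.
\end{Thm}
\begin{proof}
Put $G=F(1)$, and let $\alpha$ lie in the kernel.

\emph{Step 1.} Let $u$ be the coordinate of $\PP^1$. For an affine $S$-scheme $T$ consider $\colim_ZG(\PP^1_T\sm Z)$, where $Z$ runs through a class of closed subsets which are finite over $T$. Five classes give five presheaves:
\[\begin{array}{ll}
Q_{\rm all}:&\text{all such $Z$;}\\
Q_0,\ Q_\infty:&\text{$Z$ misses $0$, respectively $\infty$;}\\
Q:&\text{$Z$ misses both $0$ and $\infty$;}\\
Q_\cup:&\text{$Z=Z'\cup Z''$, where $Z'$ misses $0$ and $Z''$ misses $\infty$.}
\end{array}\]
Zariski descent gives a fibre sequence $Q\to Q_0\oplus Q_\infty\to Q_\cup$.

We have $Q_{\rm all}(T)=G(T(u))$. So $|Q_{\rm all}(\Delta^\bullet_{S_1})|=0$ by \ref{kron} and the assumption.

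Each of the five classes is stable under base change and under images along finite maps $D\to T$. Over the complement of such an image the transfers of $G$ are defined. So the cohomology presheaves of $Q_\cup$ and $Q_{\rm all}$ are pretheories, compatibly with the map $Q_\cup\to Q_{\rm all}$. If $T$ is henselian local, then $Z$ is a disjoint union of local schemes, each of which misses $0$ or $\infty$. So $Q_\cup(T)=Q_{\rm all}(T)$ in this case. Applying \ref{acyclic} to the kernels and cokernels on cohomology presheaves, we get $|Q_\cup(\Delta^\bullet_{S_1})|=0$.

For $T=\Spec B$, the complex $Q_0(T)$ is the value of $G$ on the localization of $B[u]$ at $1+uB[u]$. The substitution $u\mapsto\lambda u$ shows that evaluation at $0$ is an $\A^1$-homotopy equivalence $Q_0\to G$. The same holds at $\infty$. Altogether, evaluation at $0$ and $\infty$ gives
\[|Q(\Delta^\bullet_{S_1})|\simeq G(S_1)\oplus G(S_1).\tag{3}\]

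\emph{Step 2.} Consider the class
\[\beta=\alpha\cdot\Big\{\frac{u-t}{u-1}\Big\}\in H^{a+1}Q(\Gm\times S).\]
Under (3) it goes to $(\alpha\cdot\{t\},0)=0$. Now $S_1$ is the limit of affine \'etale schemes $C\to\Gm\times S$ whose closed fibre $C_s$ is a dense open subset of the torus over $k$. Moreover, a realization is the colimit of the realizations of its semi-simplicial truncations. So we find such a $C$, an integer $M$, and closed subsets
\[Z_d\subseteq\Gm\times C\times\Delta^d,\qquad0\le d\le M,\]
with the following properties. Each $Z_d$ is finite over $C\times\Delta^d$, and its faces lie in $Z_{d-1}$. The set $Z_0$ contains $\{u=t\}$ and $\{u=1\}$. Finally, $\beta$ vanishes in the realization of the truncated semi-simplicial complex $G(\PP^1_{C\times\Delta^\bullet}\sm Z_\bullet)$.

\emph{Step 3.} Let $b\in R[t]$ be a monic lift of an equation of the complement of $C_s$ in the torus. We can assume that $b$ is invertible on $C$. Put $\varphi=t^e/b$ with $e>\deg b$. On the closed fibre $\varphi$ has a zero at $t=0$ and a pole at every other point of $\PP^1_k\sm C_s$. For $N\ge2$, let $W_d\subseteq C\times\Delta^d$ be the preimage of $Z_d$ under the section $u=\varphi^N$.

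For large $N$ the closed fibre of $W_d$ is finite over $\Delta^d_k$. Indeed, $u$ and $u^{-1}$ are integral on $Z_d$. So $Z_d\subseteq V(w)$ for a monic polynomial $w(u)$ over $C\times\Delta^d$ with constant term $1$. Work on the closed fibre and let $N$ be large. Then $w(\varphi^N)$ is regular with value $1$ along $t=0$. Likewise $\varphi^{-N\deg w}w(\varphi^N)$ is regular with value $1$ along the other points of $\PP^1_k\sm C_s$. Hence the affine scheme $(W_d)_s$ is closed in $\PP^1\times\Delta^d_k$, and so it is finite. We fix one $N$ which works for all $d\le M$.

Put $T_d=(\Delta^d_S)^h$ and $C_d=(C\times\Delta^d)^h$. Let $W_d'$ be the preimage of $W_d$ in $C_d$. It is finite over $T_d$ by {\bf H2}. The map $t:C_d\to\PP^1_{T_d}$ is pro-\'etale, and it is an open immersion on the closed fibre. By Nakayama's lemma it embeds $W'_d$ as a closed subscheme. The preimage of this subscheme is $W_d'$, since any further part would be closed in $C_d$ and have empty closed fibre. So excision applies, and we get maps
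\begin{align*}
G(\PP^1_{C\times\Delta^d}\sm Z_d)&\xrightarrow{u=\varphi^N}G(C_d\sm W'_d)\xrightarrow{\ \partial\ }G_{W'_d}(C_d)[1]\\
&\simeq G_{W'_d}(\PP^1_{T_d})[1]\longrightarrow G(\PP^1_{T_d})[1]\xrightarrow{\rm trace}F(T_d)[-1].
\end{align*}
Here subscripts denote supports. All these maps are natural with respect to the face maps. By \ref{fibre}.1 each $F(S)\to F(T_d)$ is a quasi-isomorphism, so $|F(T_\bullet)|\simeq F(S)$. By Step 2 the image of $\beta$ under the composite for $d=0$ is therefore zero in $H^a(S,F)$.

\emph{Step 4.} We compute this image. The restriction of $\beta$ to $u=\varphi^N$ is $\alpha\cdot\{g\}$, where
\[g=\frac{\varphi^N-t}{\varphi^N-1}.\]
Its boundary is $\pm\alpha\cdot([D]-[D'])$, where $D$ and $D'$ are the divisors of the numerator and the denominator on $C^h$. They are finite and flat over $S$. So the trace is $\pm(\deg D-\deg D')\alpha$.

On the closed fibre $g$ has a simple zero at $t=0$, and it is a unit at the other points of $\PP^1_k\sm C_s$. Its divisor on $\PP^1_k$ has degree zero. Hence $\deg D-\deg D'=-1$, and $\alpha=0$.
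\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Connectedness of $X$ plays no role here. By the five lemma we can assume $n=\ell$.

If $R$ contains a field and $X$ is projective, we first make $R$ regular. Suppose that a class of the pair $(X,Y)$ vanishes over the completion $\hat R$. By continuity it vanishes over an $R$-algebra of finite type which maps to $\hat R$. By Artin approximation (cf. \cite{Pop86}) this algebra also maps to $R$, so the class is zero. Since $X_{\hat R}$ is regular, we can assume that $R$ is complete. We can then replace $R$ by a power series ring over $k$ which surjects onto it.

In all cases let $f:X\to S=\Spec R$ be the structure map and $i$ the inclusion of the closed point. Let $F$ be the fibre of
\[f_*\La(j)\longrightarrow i_*i^*f_*\La(j).\]
By proper base change $F(S)$ computes the cohomology of the pair $(X,Y)$. Moreover $i^*F=0$.

Let $m\ge1$ and $A=R_m(u)$. This is an excellent local ring, ind-smooth over $R$. The scheme $X_A$ is regular. It has the same dimension as $X$, and its closed fibre has the same dimension as $Y$. Since $j+m>\delta\ge\dim Y$, Proposition \ref{sigma} applies to both terms of the map defining $F(m)$. Hence
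\[\sigma_{R_m(u)}(F(m))=0\qquad\text{for all }m\ge1.\]

Now let $\alpha\in H^a(S,F)$. By \ref{symbols} we have $\alpha\cdot\{t_1,\dots,t_m\}=0$ on $S_m$ for some $m$. Theorem \ref{cancel}, applied to $S_{m-1}$ and $F(m-1)$, gives $\alpha\cdot\{t_1,\dots,t_{m-1}\}=0$ on $S_{m-1}$. After $m$ steps we get $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By restriction and corestriction we can assume that $R$ contains a primitive $\ell$-th root of unity. It defines $\tau\in H^0(S,\La(1))$ and trivializes the \'etale twists. Put
\[\HH^q=\mathrm{cone}\big(\tau:\La(q-1)\to\La(q)\big)[q].\]
For a field $L$, property {\bf ET} shows that $\HH^q(L)$ is the group $H^q(L,\mu_\ell^{\otimes q})$ placed in degree $0$.

Let $W$ be an excellent regular $R$-scheme. By \ref{purity} the coniveau spectral sequence of $\HH^q$ on $W$ has a single row. The map $\La(q)\to\HH^q[-q]$ identifies it with the top row for $\La(q)$. By {\bf ET} and \'etale purity, the cycle map identifies the latter with the $q$-th row of the \'etale coniveau spectral sequence. This row is $C^q(W,\La)$ up to the signs of the differentials (cf. \cite{JSS14}). So
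\[H^a(C^q(W,\La))\cong H^a(W,\HH^q).\tag{4}\]

Since $q-1\ge\delta$, Theorem \ref{C} gives $\HH^q(X)\simeq\HH^q(Y)$. It remains to show $\HH^q(Y)=0$. By \ref{devissage} we can replace $Y$ by a regular projective $k$-scheme $W$ with $\dim W\le\dim Y$. For $x\in W^{(a)}$ we have
\[\cd_\ell\kappa(x)\le c+\dim Y-a<q-a.\]
So $C^q(W,\La)$ is the zero complex, and (4) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $q=\dim X+c$. We have $q>\dim Y+c$ because $Y\ne X$, and $q>\delta$ by assumption. So the case $n=\ell$ is contained in Theorem \ref{B}.

In general we can assume $n=\ell^r$. By Gabber's theorem (\cite{ILO14} XV, XVIII), the fraction field of an excellent strictly henselian local domain of dimension $e$ has $\cd_\ell\le e$. With the Hochschild--Serre spectral sequence and the dimension formula this gives
\[\cd_\ell\kappa(x)\le\dim X+c-a\qquad\text{for }x\in X^{(a)}.\tag{5}\]
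Therefore the sequence
\[0\to C^q(X,\Z/\ell)\to C^q(X,\Z/\ell^r)\to C^q(X,\Z/\ell^{r-1})\to0\]
is exact on the right. It is exact on the left by the surjectivity of the norm residue maps (cf. \cite{Voe11}). The claim follows by induction on $r$.
\end{proof}

\begin{Cor}
Let $R$ be an excellent henselian local domain with $\dim R\ge1$, and let $n$ be invertible in $R$. Assume $\cd_\ell k\le c$ for all $\ell\mid n$. Let $K$ be a finitely generated extension of the fraction field of $R$, of transcendence degree $e$, and put $q=\dim R+e+c$. Suppose that $\Q\subseteq R$, or that $c\ge1$ and $\dim R+e\le3$. Then
\[H^q(K,\Z/n(q-1))\longrightarrow\prod_vH^q(K_v,\Z/n(q-1))\]
is injective, where $v$ runs through the discrete valuations of $K$.
\end{Cor}
\begin{proof}
The field $K$ has a regular model $X$ which is projective over $R$ in the first case (cf. \cite{Tem08}) and proper over $R$ in the second (cf. \cite{CP19}). Its dimension is $\dim R+e$. An element of the kernel has no residues on $X$. So it vanishes by Theorem \ref{A}.
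\end{proof}

This applies, for example, to all finitely generated extensions of the fraction fields of $\mathbb C[[x_1,\dots,x_m]]$ and $\Q_p[[x_1,\dots,x_m]]$. It also applies to all finite extensions of the fraction field of $\Z_p[[x,y]]$.

\begin{Cor}
In the situation of Theorem \ref{A}, grade the Kato complex of $X\sm Y$ by the dimension of the closures in $X$. Then
\[\KH_{a+1}(X\sm Y,\Z/n)\cong\KH_a(Y,\Z/n)\qquad\text{for all }a.\]
If $k$ is finite, $c=1$, and $Y_{\rm red}$ is a strict normal crossing divisor, then this group is the homology group $H_a(\Gamma_Y,\Z/n)$ of the dual complex of $Y$.
\end{Cor}
\begin{proof}
The first claim follows from the localization sequence and Theorem \ref{A}. The second is the Hasse principle over finite fields (cf. \cite{KS12}).
\end{proof}

\begin{Rem}\label{sharp}
The bound $q>\dim Y+c$ in Theorem \ref{B} cannot be lowered. Let $k$ contain the $\ell$-th roots of unity and satisfy $H^c(k,\La)\ne0$. Take $R=k[[t]]$ and $X=\PP^d_R$. By (4) and the projective bundle formula, $H^d(C^{d+c}(X,\La))$ contains $H^0(C^c(\Spec R,\La))=H^c(k,\La)$.

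Theorem \ref{C} can fail for $j<\dim Y$. For $j=0$ and a relative curve whose closed fibre is a polygon of lines, we have $H^1(X,\La(0))=0$ and $H^1(Y,\La(0))=\La$.
\end{Rem}

\section{Motivic cohomology and cycle maps}

\begin{Thm}
Let $R$, $X$, $Y$, $n$ and $\delta$ be as in the introduction. Assume $\cd_\ell k\le c$ for all $\ell\mid n$, and let $j\ge\max(\delta,\dim Y+c)$.
\begin{enumerate}
\item The cycle map
\[H^i(X,\Z/n(j))\longrightarrow H^i_\et(X,\mu_n^{\otimes j})\]
is an isomorphism for all $i$.
\item These groups are finite if $k$ is separably closed or finite, or if $k$ is a higher local field whose final residue characteristic does not divide $n$.
\end{enumerate}
\end{Thm}
\begin{proof}
1.) By the five lemma and a transfer argument we can assume that $n=\ell$ and that $R$ contains a primitive $\ell$-th root of unity. By Theorem \ref{B} and (4), the map
\[\tau:\La(j')(X)\to\La(j'+1)(X)\]
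is a quasi-isomorphism for all $j'\ge j$. On the \'etale side $\tau$ is invertible. So we can increase $j$ until $j\ge\dim X+c$. Then \ref{purity}, {\bf ET} and (5) show that the cycle map is an isomorphism on the first pages of the coniveau spectral sequences.

2.) By \'etale proper base change the groups equal $H^i_\et(Y,\mu_n^{\otimes j})$. The cohomology groups of $Y$ over a separable closure of $k$ are finite. For the fields listed, the Galois cohomology of a finite $\Z/n$-module is finite. The Hochschild--Serre spectral sequence gives the claim.
\end{proof}

\end{document}
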